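# Special Lagrangian fibrations near a large complex structure limit: general Kähler classes and a power-law rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Ricci-flat Calabi–Yau $n$-folds $X_t$ in a maximal degeneration carry a special Lagrangian torus fibration outside a set of relative volume $O(|\log|t||^{-1/(8n+16)})$. The family need not be projective and may have several parameters. The Kähler class need not be rational, and the estimate is uniform in the class. The proof uses the heat flow and $\varepsilon$-regularity for Einstein metrics, and no non-archimedean geometry.

## 1. Introduction

Let $(X,\omega)$ be a Kähler $n$-fold with a holomorphic volume form $\Omega$. A real $n$-dimensional submanifold is *special Lagrangian of phase* $\phi\in\mathbb R/\pi\mathbb Z$ if $\omega$ and $\operatorname{Im}(e^{-i\phi}\Omega)$ vanish on it.

### Previous results

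Goldstein [G, Theorem 3] considered Calabi–Yau hypersurfaces close to a torus-invariant anticanonical divisor, such as quintics close to $z_1\cdots z_5=0$. He constructed special Lagrangian torus fibrations near compact subsets of the smooth part of that divisor. His metric is induced from the ambient space and is not the Ricci-flat one. For the quintics $z_1\cdots z_5=t\sum z_j^5$, such a region carries only a fraction $O(|\log|t||^{-3})$ of the Ricci-flat volume. Ruan [R] extended these fibrations much further, again for induced metrics.

For the Ricci-flat metric, the *metric SYZ conjecture* asks for a fibration on almost all of the volume. After the work of Gross–Wilson [GW] on K3 surfaces, it was proved for the Fermat family by Y. Li [L1], and for more general hypersurfaces by Hultgren–Jonsson–Mazzon–McCleerey [HJMM] and others, using [L2]. The best general result combines Li [L3] with Blum–Liu [BL]:

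> Let $(X,L)\to\Delta^*$ be a polarised maximal degeneration of projective Calabi–Yau manifolds, and let $\delta>0$. For all sufficiently small $t$, the Ricci-flat metric in $c_1(L)$ has a special Lagrangian torus fibration on an open subset of $X_t$ of relative volume at least $1-\delta$.

This theorem concerns one parameter and one fixed rational class, and it gives no rate. The threshold for $t$ depends on $L$, so irrational classes do not follow by approximation. In the special case of polarised irreducible hyperkähler manifolds with $b_2\ge5$, Engel–Mauri [EM] deduce a global fibration.

### New results

Let $(\mathcal X,\omega_{\mathcal X})$ be a Kähler manifold of dimension $n+m$. Let $\pi=(t_1,\dots,t_m):\mathcal X\to\Delta^m$ be a proper holomorphic map with connected fibres $X_t$. We assume that $\pi$ is *semistable*. This means that $\{t_1\cdots t_m=0\}$ is a simple normal crossing divisor, and that each point of $X_0$ is the centre of coordinates in which
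$$t_j=\prod_{i\in I_j}z_i,\qquad I_1,\dots,I_m\text{ disjoint and nonempty}.$$
Let $\Omega$ be a holomorphic section of $K_{\mathcal X/\Delta^m}$ with no zeros off this divisor, and put $\Omega_t=\Omega|_{X_t}$.

A *vertex* is a point $p\in X_0$ that lies on $n+m$ components of the divisor and has $\Omega(p)\ne0$. The family is *maximal* if it has a vertex. Near a vertex, $X_t$ contains the *vanishing torus*
$$T_p=\{|z_i|=|t_j|^{1/|I_j|}\text{ for all }j\text{ and }i\in I_j\}.$$
For $m=1$, every maximal degeneration in the sense of [L3] takes this form after semistable reduction and multiplication of $\Omega$ by a power of $t$.

Throughout the paper,
$$\alpha=\frac1{8n+16}.$$

**Theorem A.** *Fix a maximal family as above and $\Lambda\ge1$. There are constants $R_0,C$ with the following property. Suppose $R\ge R_0$ and $R\le|\log|t_j||\le\Lambda R$ for all $j$. Let $\omega$ be any Ricci-flat Kähler form on $X_t$ such that*

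*(i) $\big(\int_{X_t}\omega\wedge\omega_{\mathcal X}^{n-1}\big)^n\le\Lambda\int_{X_t}\omega^n$;*

*(ii) $[\omega]$ restricts to zero on each vanishing torus.*

*Then there is an open set $W\subset X_t$ with*
$$\operatorname{Vol}_\omega(X_t\setminus W)\le C R^{-\alpha}\operatorname{Vol}_\omega(X_t)$$
*that is a smooth fibre bundle whose fibres are special Lagrangian tori for $(\omega,\Omega_t)$. All fibres have the same phase, and each is isotopic to a vanishing torus.*

Condition (ii) is necessary for the tori $T_p$ to be isotopic to Lagrangians. It holds for every class restricted from $\mathcal X$, because $T_p$ lies in a polydisc. Condition (i) holds with a single $\Lambda$ on any compact set of Kähler classes of $\mathcal X$.

Theorem A therefore contains the theorem quoted above and strengthens it in three ways:

- It gives a power-law bound for the uncovered volume.
- It allows non-projective families and irrational classes, uniformly in the class.
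- It allows several parameters with comparable logarithms, uniformly in the direction of approach.

For hypersurfaces, the setting of [G], we get the following version.

**Theorem B.** *Let $(\mathcal N,\omega_{\mathcal N})$ be a compact Kähler $(n+1)$-fold. Let $\eta\in H^0(-K_{\mathcal N})$ define a reduced simple normal crossing divisor with a zero-dimensional stratum. Let $\mathcal K\subset H^0(-K_{\mathcal N})$ be a compact set of sections whose restrictions to all strata are transverse to zero. Assume that the hypersurfaces $\{\eta=tF\}$ are connected. Then Theorem A holds for them, with $R=|\log|t||$ and with $\omega_{\mathcal N}$ in (i), uniformly for $F\in\mathcal K$.*

For Goldstein's quintics, and for $z_1\cdots z_5=tF$ with $F$ generic, the uncovered fraction of the Ricci-flat volume is thus $O(|\log|t||^{-1/40})$.

We do not claim that the exponent is optimal. We do not construct singular fibres, and unlike [L3] we do not identify a limit metric.

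### The local theorem

Both theorems follow from a statement about a single manifold. Put $T=\mathbb R^n/2\pi\mathbb Z^n$ and write $(\mathbb C^*)^n=\mathbb R^n\times T$, with logarithmic coordinates $\zeta=x+i\theta$. Let $\omega_0=\frac i2\sum d\zeta_j\wedge d\bar\zeta_j$, with metric $g_0$ and volume $|\cdot|$. For $A\subset\mathbb R^n$ put $U_A=A\times T$.

**Theorem C.** *Given $n$ and $\Lambda\ge1$, there are $R_0,C$ with the following property. Let $R\ge R_0$, and let $Q\subset\mathbb R^n$ be open and convex with $B(0,R/\Lambda)\subset Q\subset B(0,\Lambda R)$. Let $(X,\omega)$ be a compact Ricci-flat Kähler $n$-fold containing $U=U_Q$ as an open complex submanifold. Assume:*

*(a) $\omega^n=|e^h|^2\omega_0^n$ on $U$, with $h$ holomorphic and $|h|\le1/R$;*

*(b) there is a smooth closed semipositive $(1,1)$-form $\beta$ on $X$ with $\beta\ge\omega_0$ on $U$ and*
$$\int_X\beta\wedge\omega^{n-1}+\int_X\beta^{n-1}\wedge\omega\le\Lambda R^n;$$

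*(c) $\omega$ is exact on $U$.*

*Then there are an open set $Y\subset Q$ and a smooth open embedding*
$$Y\times T\to U,\qquad(y,\theta)\mapsto(y+\xi_y(\theta),\theta),$$
*whose image $W$ satisfies $|U\setminus W|\le CR^{n-\alpha}$. It maps each $\{y\}\times T$ to a special Lagrangian torus for $(\omega,\,e^hd\zeta_1\wedge\dots\wedge d\zeta_n)$.*

The proof has four steps.

1. The functions $x_j$ are harmonic. Heat smoothing and Bochner's formula then show that $\omega$ has nearly constant coefficients, in measure, over most cubes in $Q$.
2. It follows that many small metric balls have almost Euclidean volume, and hence bounded geometry.
3. An area estimate for holomorphic discs shows that these balls cannot leave $U$. This turns closeness in measure into uniform closeness.
4. The flat tori are perturbed to special Lagrangians.

Several ingredients are borrowed. Cohomological $L^1$ bounds against a logarithmic reference form, and their integration along segments, were used by Li–Tosatti [LT] to bound diameters. The use of Bochner's formula is in the spirit of Cheeger–Colding [CC]. The last step is a uniform version of McLean's deformation argument [Mc], as in [G] and Zhang [Z].

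## 2. Preliminaries

Let $g$ be the Riemannian metric of $\omega$. Let $\mathbb B_r\subset\mathbb C^n$ be the Euclidean ball of radius $r$, and let $v_{2n}$ be the volume of $\mathbb B_1$. Besides Bishop–Gromov comparison, we use the following standard facts about a compact Ricci-flat Kähler $n$-fold.

**(F1)** [LY] A positive solution of $\partial_su=\Delta u$ satisfies $|\nabla u|^2/u-\partial_su\le nu/s$.

**(F2)** There are $\delta_n,c_n,C_n>0$ such that the following holds. If $\operatorname{Vol}B_g(p,\ell)\ge(1-\delta_n)v_{2n}\ell^{2n}$, then $B_g(p,\ell)$ contains a holomorphic coordinate ball $\mathbb B_r$ centred at $p$, with $r=c_n\ell$, on which $C_n^{-1}g_{\rm euc}\le g\le C_ng_{\rm euc}$.

Indeed, Anderson's $\varepsilon$-regularity theorem [A, §3] controls the injectivity radius, the curvature and its derivatives near $p$ at scale $\ell$. Holomorphic coordinates of definite size then exist by [TY, Proposition 1.2].

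**(F3)** (Chern–Lu [Lu]) If $\omega'$ is a flat Kähler form on an open subset, then $\log\operatorname{tr}_\omega\omega'$ is $g$-subharmonic there.

We also need a local estimate.

**(F4)** (Calabi–Yau estimates; see [SW]) A Ricci-flat Kähler metric on $\mathbb B_1$ that lies between $\frac12g_{\rm euc}$ and $2g_{\rm euc}$ has $C^k$ norm at most $C(n,k)$ on $\mathbb B_{1/2}$.

In §§2–5 we work under the hypotheses of Theorem C. Constants $c,C$ depend only on $n,\Lambda$, and $C_n$ depends only on $n$. We always take $R$ large. Integrals over subsets of $U$ use $dV_0$ unless otherwise indicated. By (a), $dV_g=(1+O(1/R))\,dV_0$ on $U$. Put
$$M=R^\alpha,\qquad\delta=M^{-1/5},\qquad\varepsilon=M^{-1/11},\qquad D=\frac R{\Lambda M},\qquad Q'=\Big(1-\frac1M\Big)Q.$$
Thus $R^{1/2}=M^{4n+8}$. By convexity, $Q'+B(0,D)\subset Q$.

Write $\omega=\frac i2\sum G_{jk}\,d\zeta_j\wedge d\bar\zeta_k$ on $U$, and define
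$$\sigma=\operatorname{tr}G^{-1},\qquad\tau=\operatorname{tr}G,\qquad\kappa(p)=\int_{B_g(p,1)}\operatorname{tr}_\omega\beta\,dV_g.$$
Then
$$\int_U(\sigma+\tau+\kappa)\le CR^n.\tag{1}$$
For $\sigma$ and $\tau$, this follows from (b) and the inequalities $\sigma\omega^n\le n\beta\wedge\omega^{n-1}$ and $\tau\omega_0^n\le n\omega\wedge\beta^{n-1}$. For $\kappa$, it follows from (b), Fubini's theorem and Bishop's bound $\operatorname{Vol}B_g(q,1)\le v_{2n}$.

## 3. The metric varies slowly in measure

Let $\Xi\subset\mathbb C^n$ be the finite set of vectors $e_j$, $e_j+e_k$, $e_j+ie_k$. Define $b:U\to\mathbb R^\Xi$ by
$$b_v=\Big|\partial\sum_jv_jx_j\Big|_g.$$
By polarisation, the entries of $G^{-1}$ are fixed linear combinations of the $b_v^2$. Also $|b|\le C_n\sigma^{1/2}$.

**Lemma 1.** *There is a Lipschitz map $a:X\to\mathbb R^\Xi$ with*
$$\int_{U_{Q'}}|a-b|\le CM^2R^{n-1/2},\qquad\int_U|da|_{g_0}\le CMR^{n-1/2}.$$

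*Proof.* Choose $\chi\in C_c^\infty(Q)$ equal to $1$ on $Q'$, with $k$-th derivatives at most $C(M/R)^k$ for $k\le2$. Put $f_j=\chi(x)x_j$, extended by zero to $X$. Its first and second $x$-derivatives are bounded by $CM$ and $CM^2/R$.

Each $x_k$ is pluriharmonic, hence $g$-harmonic, so
$$\Delta f_j=\sum_{k,l}\frac{\partial^2f_j}{\partial x_k\partial x_l}\langle dx_k,dx_l\rangle_g.$$
With norms taken on $(X,g)$, estimate (1) gives
$$\|\Delta f_j\|_1\le CM^2R^{n-1},\qquad\|\nabla f_j\|_2^2\le CM^2R^n.$$

Let $\tilde f_j=e^{R\Delta}f_j$. The integrated Bochner formula and the spectral theorem give
$$\|\nabla^2\tilde f_j\|_2^2=\|\Delta\tilde f_j\|_2^2\le R^{-1}\|\nabla f_j\|_2^2\le CM^2R^{n-1}.\tag{2}$$

Integrating (F1) over $X$ gives $\int|\nabla u|^2/u\le(n/s)\int u$. By Cauchy–Schwarz, and by splitting the initial data into positive and negative parts,
$$\|\nabla e^{s\Delta}\varphi\|_1\le(n/s)^{1/2}\|\varphi\|_1$$
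for every continuous $\varphi$. Since $\tilde f_j-f_j=\int_0^Re^{s\Delta}\Delta f_j\,ds$, we obtain
$$\|\nabla(\tilde f_j-f_j)\|_1\le2\sqrt{nR}\,\|\Delta f_j\|_1\le CM^2R^{n-1/2}.\tag{3}$$

Set $a_v=|\partial\sum_jv_j\tilde f_j|_g$. Since $f_j=x_j$ on $U_{Q'}$, the first claim follows from (3).

The complex structure is parallel, so Kato's inequality gives $|da|_g\le C_n\sum_j|\nabla^2\tilde f_j|$. Moreover $|da|_{g_0}\le\tau^{1/2}|da|_g$. The second claim now follows from (1), (2) and Cauchy–Schwarz. ∎

Tile $\mathbb R^n$ by cubes $K$ of side $100nM$, and write $\lambda K$ for the concentric dilate. Consider only the cubes with $5K\subset Q'$. Since $M\ll D$, they cover $(1-2/M)Q$, and hence all of $Q$ except for volume $CR^n/M$. The cubes $5K$ have bounded overlap.

Let $a_K$ be the mean of $a$ on $U_{5K}$. The $L^1$ Poincaré inequality on $(U_{5K},g_0)$ has constant at most $CM$. So Lemma 1 gives
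$$\sum_K\int_{U_{5K}}|b-a_K|\le CM^2R^{n-1/2}.\tag{4}$$

Call $K$ *good* if, on $U_{5K}$,

- the mean of $\sigma+\tau+\kappa$ is at most $M$, and
- the mean of $|b-a_K|$ is at most $M^3R^{-1/2}$.

By (1), (4) and Chebyshev's inequality,
$$\Big|U\setminus\bigcup_{K\text{ good}}U_K\Big|\le CR^n/M=CR^{n-\alpha}.\tag{5}$$

**Lemma 2.** *For each good cube $K$ there is a constant Hermitian matrix $H$, with $(3M)^{-1}\le H\le3M$ and $\det H=1+O(1/R)$, such that*
$$(1-\delta)H\le G\le(1+\delta)H$$
*on $U_{5K}$ outside a set $E$ with $|E|\le C\delta^{-1}M^{-3n-7/2}$.*

*Proof.* By Chebyshev's inequality there is $q_0\in U_{5K}$ at which $\sigma+\tau\le3M$ and $|b-a_K|\le3M^3R^{-1/2}$. Put $H=G(q_0)$. It has the stated bounds and determinant. Since $|U_{5K}|\le CM^n$,
$$\int_{U_{5K}}|b-b(q_0)|\le CM^{n+3}R^{-1/2}=CM^{-3n-5}.$$

At a point where $|b-b(q_0)|\le c\delta M^{-3/2}$ we have $\|G^{-1}-H^{-1}\|\le C_nc\delta/M$, because $|b(q_0)|\le C_nM^{1/2}$. As $H^{-1}\ge(3M)^{-1}$, the required inequality holds at such a point if $c$ is small. Chebyshev's inequality bounds the measure of the remaining set. ∎

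## 4. Uniform closeness on good cubes

A small $g$-ball centred in $U$ could a priori leave $U$ through a very thin set. The next lemma excludes this for coordinate balls.

**Lemma 3.** *Let $\mathbb B_r\subset X$ be a holomorphic coordinate ball centred at $p\in U_{Q'}$. Suppose that $N\ge1$ and*
$$r^{2-2n}\int_{\mathbb B_r}\beta\wedge\omega_{\rm euc}^{n-1}\le N.$$
*If $D/N$ exceeds a constant depending only on $n$, then $\mathbb B_{r/2}\subset U$, and $\omega_0\le C_nNr^{-2}\omega_{\rm euc}$ on $\mathbb B_{r/2}$.*

*Proof.* Rescale the coordinates so that $r=1$. The set
$$S=\{q\in U:|x(q)-x(p)|\le D/4\}$$
is a compact neighbourhood of $p$. It suffices to prove that
$$\omega_0\le C_nN\omega_{\rm euc}\quad\text{at every }q\in S\cap\mathbb B_{1/2}.\tag{6}$$
Indeed, follow a ray from $p$ in $\mathbb B_{1/2}$. While it stays in $S$, (6) gives $|x-x(p)|\le C_n\sqrt N<D/4$. So the ray never reaches $\partial S$.

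Fix such a point $q$. For a unit vector $v$, let $\Sigma_v=\{q+\lambda v:|\lambda|<1/2\}$. The mean of $\int_{\Sigma_v}\beta$ over $v$ is a dimensional constant times $\int_{q+\mathbb B_{1/2}}\beta\wedge\omega_{\rm euc}^{n-1}$. To see this, write $\beta=i\partial\bar\partial\varphi$. Both quantities are constant multiples of the radial derivative of the spherical mean of $\varphi$ at radius $1/2$.

Hence, for $v$ in a set of at least half the measure of the unit sphere,
$$\int_{\Sigma_v}\beta\le A:=C_nN.$$
Fix such a $v$. Define $\psi=\min(|x-x(q)|,D/2)$ on $U$, and $\psi=D/2$ on $X\setminus U$. This function is Lipschitz on $X$, since it is constant outside a compact subset of $U$.

We have $|d\psi|_{g_0}\le1$. By conformal invariance, the Dirichlet integral of $\psi$ on $\Sigma_v$ is at most $\int_{\Sigma_v\cap U}\omega_0\le A$. Cauchy–Schwarz in polar coordinates then gives a radius $\varrho\in(1/4,1/2)$ such that $\psi$ oscillates by at most $4\sqrt A$ on $|\lambda|=\varrho$. Let $\Sigma$ be the closed disc $|\lambda|\le\varrho$.

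We claim that $\Sigma\subset U$. If not, $\psi$ takes every value in $[0,D/2]$ on $\Sigma$. At least $D/6-2\sqrt A-3$ of the numbers $3j\in[0,D/2-2]$, $j\in\mathbb Z$, have distance more than $1$ from the interval $\psi(\partial\Sigma)$. For each of these choose $q_j\in\Sigma$ with $\psi(q_j)=3j$.

The unit $g_0$-balls about the $q_j$ are disjoint embedded Euclidean balls in $U$, and they miss $\partial\Sigma$. So $\Sigma$ meets each of them in a closed analytic curve through the centre. By Lelong's inequality, each such curve has $\omega_0$-area at least $\pi$. Therefore
$$A\ge\pi\big(D/6-2\sqrt A-3\big),$$
which is false when $D/N$ is large. This proves the claim.

Now $d\zeta/d\lambda$ is a holomorphic map $\Sigma\to\mathbb C^n$ with squared $L^2$ norm at most $A$. The mean value inequality gives $|v|_{g_0}^2\le16A/\pi$ at $q$. A nonnegative Hermitian form that is at most $B$ on half of the unit sphere is at most $C_nB$ on the whole sphere. This proves (6). ∎

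**Proposition 4.** *For every good cube $K$, with $H$ as in Lemma 2,*
$$(1-\varepsilon)H\le G\le(1+\varepsilon)H\quad\text{everywhere on }U_{3K}.$$

*Proof.* Let $\omega_H$ and $g_H$ be the flat Kähler form and metric on $U$ defined by $H$. Their volume form is $(1+O(1/R))\,dV_0$. Put $\ell=(3M)^{-1/2}$. A vector with $|v|_H<\ell$ has $|v|_{g_0}<1$. So the $g_H$-balls of radius $\ell$ centred in $U_{4K}$ are embedded Euclidean balls in $U_{5K}$.

*Step 1: regular points.* On $U_{5K}$ let $w=\mathbf 1_E\,(\operatorname{tr}_{\omega_H}\omega)^{1/2}$. Then
$$|v|_g\le(1+\delta+w)|v|_H\tag{7}$$
for all tangent vectors. Also
$$\int_{U_{5K}}\operatorname{tr}_{\omega_H}\omega\le3M\int_{U_{5K}}\tau\le CM^{n+2}.$$
By Lemma 2 and Cauchy–Schwarz, $\int_{U_{5K}}w\le C\delta^{-1/2}M^{-n-3/4}$.

For $p\in U_{4K}$ and $|v|_H<\ell$, put
$$J(p,v)=\int_0^1w(p+sv)\,ds,$$
and let $J(p)$ be its mean over these $v$. By Fubini's theorem, $\int_{U_{4K}}J\le\int_{U_{5K}}w$.

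Call $p\in U_{4K}$ *regular* if $J(p)\le\delta^2$ and $\kappa(p)\le M^{2n+2}$. Since $\int_{U_{5K}}\kappa\le CM^{n+1}$, the non-regular points have measure at most
$$C\delta^{-5/2}M^{-n-3/4}+CM^{-n-1}\le CM^{-n-1/4}=o(\ell^{2n}).\tag{8}$$

*Step 2: bounded geometry at a regular point $p$.* Let
$$\mathcal G=\{p+v:\ |v|_H<\ell,\ J(p,v)\le\delta\}\setminus E,\qquad B=B_g(p,(1+2\delta)\ell).$$
Integrating (7) along segments shows that $\mathcal G\subset B$. The condition $J(p,v)\le\delta$ fails for at most a fraction $\delta$ of the vectors $v$, and $|E|\le\delta\ell^{2n}$. Hence
$$\operatorname{Vol}_g\mathcal G\ge(1-C\delta)v_{2n}\ell^{2n}.$$
Bishop's upper bound for $\operatorname{Vol}_gB$ now gives
$$\operatorname{Vol}_g(B\setminus\mathcal G)\le C\delta\ell^{2n}.\tag{9}$$
The lower volume bound also lets us apply (F2) to $B$. We get a coordinate ball $\mathbb B_r\subset B\subset B_g(p,1)$ centred at $p$, with $r$ comparable to $\ell$ and $g$ uniformly equivalent to $g_{\rm euc}$.

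*Step 3: the pointwise estimate near $p$.* We have
$$r^{2-2n}\int_{\mathbb B_r}\beta\wedge\omega_{\rm euc}^{n-1}\le CM^{n-1}\kappa(p)\le CM^{3n+1},$$
whereas $D=M^{8n+15}/\Lambda$. By Lemma 3, $\mathbb B_{r/2}\subset U$, and on this ball
$$\operatorname{tr}_\omega\omega_H\le3M\sigma\le CM^{3n+3}.$$

Consider the function
$$u=\max\Big\{0,\ \log\Big(\frac{1-\delta}{n}\operatorname{tr}_\omega\omega_H\Big)\Big\}$$
on $\mathbb B_{r/2}$. It is subharmonic by (F3). It is at most $C\log M$, and it vanishes on $\mathcal G$ by Lemma 2. In the coordinates of $\mathbb B_r$, it is a subsolution of a uniformly elliptic equation in divergence form. The De Giorgi–Moser mean value inequality and (9) give
$$\sup_{\mathbb B_{r/4}}u\le Cr^{-2n}\int_{\mathbb B_{r/2}}u\,dV_g\le C\delta\log M.$$

So on $\mathbb B_{r/4}$ the eigenvalues $\lambda_j$ of $\omega_H$ with respect to $\omega$ satisfy
$$\sum\lambda_j\le n+C\delta\log M,\qquad\prod\lambda_j=1+O(1/R).$$
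Thus $\sum(\lambda_j-1-\log\lambda_j)\le C\delta\log M$, and $|\lambda_j-1|\le C(\delta\log M)^{1/2}=o(\varepsilon)$. This proves the asserted inequality on $\mathbb B_{r/4}$.

*Step 4: covering.* A path from $p$ that leaves $\mathbb B_{r/4}$ has $g$-length at least $2c\ell$ before its first exit, for some $c>0$. By Step 3, its $g_H$-length is then at least $c\ell$. So $\mathbb B_{r/4}$ contains the $g_H$-ball of radius $c\ell$ about $p$.

By (8), every $g_H$-ball of radius $c\ell$ centred in $U_{3K}$ contains a regular point. The inequality therefore holds on all of $U_{3K}$. ∎

## 5. The fibration: proof of Theorem C

Here $o(1)$ denotes a quantity that tends to $0$ as $R\to\infty$, at a rate depending only on $n,\Lambda$.

**Rescaling.** Fix a good cube $K$. The restriction of $\omega$ to $\{x\}\times T$ is $-\sum_{j<k}\operatorname{Im}G_{jk}\,d\theta_j\wedge d\theta_k$, and it is exact by (c). So the mean of $G$ over this torus is a real symmetric matrix. Let $P$ be this mean at the centre of $K$. By Proposition 4,
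$$(4M)^{-1}\le P\le4M,\qquad(1-3\varepsilon)P\le G\le(1+3\varepsilon)P\ \text{ on }U_{3K}.$$

Put $\rho=2\pi\sqrt{nM}$ and
$$\zeta'=x'+i\theta'=\rho^{-1}P^{1/2}\zeta,\qquad\omega'=\rho^{-2}\omega.$$
In the coordinates $\theta'$, the torus $T$ is a flat torus of diameter at most $1$. Let $K_s$ be the open $s$-neighbourhood of $K$ in the coordinates $x'$. A unit vector in these coordinates has $g_0$-length at most $4\pi\sqrt n\,M$, so $K_5\subset3K$.

All Hölder norms below are taken in the primed coordinates on the universal cover. This makes the estimates independent of the injectivity radius of $T$.

The mean $c_h$ of $e^h$ over $\{x\}\times T$ is independent of $x$, and $c_h=1+O(1/R)$. Put
$$\Omega'=i^{-n}c_h^{-1}e^h\,d\zeta_1'\wedge\dots\wedge d\zeta_n'.$$
Its integral over $T$ is real. By (F4), interpolation and Cauchy's estimates,
$$\|\omega'-\omega_{\rm euc}\|_{C^3}+\|c_h^{-1}e^h-1\|_{C^3}=o(1)\quad\text{on }U_{K_4}.\tag{10}$$

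**The equation.** Let $\mathcal B$ be the space of $C^{1,1/2}$ maps $\xi:T\to\mathbb R^n$ with mean zero. Let $\mathcal B'$ be the space of pairs consisting of an exact $2$-form and an $n$-form of integral zero on $T$, both of class $C^{0,1/2}$. Exactness is meant in the sense of distributions.

For $y\in K_3$ and $\|\xi\|<1$, let $\iota(\theta')=(y+\xi(\theta'),\theta')$ and
$$\mathcal F(y,\xi)=(\iota^*\omega',\ \iota^*\operatorname{Im}\Omega').$$
This is a smooth map. It takes values in $\mathcal B'$ by (c) and the choice of $c_h$. By (10), it differs by $o(1)$ in $C^1$ norm from
$$\mathcal F_0(\xi)=\Big(\sum_jd\xi_j\wedge d\theta'_j,\ \ \operatorname{Im}\det(I-i\nabla\xi)\,d\theta'_1\wedge\dots\wedge d\theta'_n\Big).$$

We have $\mathcal F_0(0)=0$. If we identify $\xi$ with the $1$-form $\sum\xi_jd\theta_j'$, the derivative of $\mathcal F_0$ at $0$ is $\mathcal L=(d,*d^*)$. By Hodge theory, $\mathcal L:\mathcal B\to\mathcal B'$ is an isomorphism.

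Its inverse is bounded in terms of $n$ alone. Indeed, interior Schauder estimates on balls of radius $A$ in the universal cover give
$$\sup|\nabla\xi|\le C_nA^{-1}\sup|\xi|+C(n,A)\|\mathcal L\xi\|.$$
Since $\xi$ has mean zero and $\operatorname{diam}T\le1$, we have $\sup|\xi|\le\sup|\nabla\xi|$. Taking $A=2C_n$ bounds the $C^1$ norm of $\xi$. A second application of the Schauder estimate bounds its $C^{1,1/2}$ norm.

Hence there is $r_1=r_1(n)>0$ such that, for large $R$, the map $\xi\mapsto\xi-\mathcal L^{-1}\mathcal F(y,\xi)$ is a $\frac12$-contraction of the ball $\|\xi\|\le r_1$ into itself. For each $y\in K_3$, this ball therefore contains exactly one zero $\xi_y$ of $\mathcal F(y,\cdot)$. Since $\mathcal F(y,0)$ and $\partial_y\mathcal F$ are $o(1)$,
$$\|\xi_y\|+\|\partial_y\xi_y\|=o(1).\tag{11}$$
Elliptic regularity and the implicit function theorem show that $\xi_y(\theta)$ is smooth in $(y,\theta)$. The graphs of $y+\xi_y$ are special Lagrangian.

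By (11), for each $\theta$ the map $y\mapsto y+\xi_y(\theta)$ is $C^1$-close to the identity on the convex set $K_3$. So it is an open embedding, and the image of $K_1$ contains $K$.

**Gluing.** Return to the original coordinates. Neither the equation $\mathcal F=0$ nor the mean-zero condition depends on the cube.

Suppose $K,\tilde K$ are good and $K_3\cap\tilde K_3\ne\emptyset$. Then their matrices $P,\tilde P$ agree up to a factor $1+O(\varepsilon)$, so the associated norms are uniformly equivalent. By (11) and uniqueness, the two solutions $\xi_y$ coincide for $y\in K_3\cap\tilde K_3$. We thus obtain a local diffeomorphism
$$Y\times T\to U,\qquad Y=\bigcup_{K\text{ good}}K_1.$$

To see that it is injective, suppose the tori of $y\in K_1$ and $\tilde y\in\tilde K_1$ meet. They meet over $K_2\cap\tilde K_2$, so the two norms are equivalent, and (11) gives $\tilde y\in K_3$. Injectivity on $K_3$ then gives $y=\tilde y$.

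The image contains $U_K$ for every good $K$. Estimate (5) completes the proof of Theorem C. ∎

## 6. Degenerations

### Proof of Theorem A

Constants now depend on the family and on $\Lambda$.

**Charts and volume.** The following computation is standard; compare [BJ]. There are finitely many vertices. Near a vertex $p$ put
$$U_p=X_t\cap\{|z_i|<R^{-2}\text{ for all }i\}.$$
These sets are disjoint for large $R$. Discard one index from each $I_j$, and use $\zeta_i=-\log z_i$ for the remaining $n$ indices. This identifies $U_p$ with $U_Q$, where $Q$ is a product of standard simplices of sizes $|\log|t_j||-O(\log R)$. After a translation, $Q$ is as in Theorem C for some fixed constant $\Lambda'$. Since $\Omega(p)\ne0$,
$$\Omega_t=c_pe^hd\zeta_1\wedge\dots\wedge d\zeta_n\quad\text{on }U_p,\qquad|h|\le CR^{-2},$$
with $c_p\ne0$ independent of $t$. So the $|\Omega_t|^2$-mass of $U_p$ is comparable to $R^n$.

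Cover $X_0$ by finitely many centred coordinate polydiscs of radius at most $1$, using the above coordinates at the vertices. They cover $X_t$ for large $R$. In each polydisc, $\Omega$ is a unit times $\prod z_i^{a_i}$ times the standard generator of $K_{\mathcal X/\Delta^m}$, where $a_i\ge0$ and $i\in\bigcup I_j$. In polar coordinates, the mass of $X_t$ in the polydisc is at most
$$C\int e^{-2\sum a_ix_i}\,dx\quad\text{over}\quad\Big\{x_i\ge0,\ \sum_{i\in I_j}x_i=|\log|t_j||\ \text{ for all }j\Big\}.$$

If the centre is not a vertex, then either this polytope has dimension less than $n$, or some $a_i$ is positive. In both cases the mass is $O(R^{n-1})$. If the centre is a vertex $p$, the part outside $U_p$ has some $x_i\le2\log R$, and its mass is $O(R^{n-1}\log R)$. Therefore
$$\int_{X_t}|\Omega_t|^2\asymp R^n,\qquad\int_{X_t\setminus\bigcup U_p}|\Omega_t|^2\le CR^{n-1}\log R.\tag{12}$$

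**The form $\beta$.** For each component $Z$ of $\{t_1\cdots t_m=0\}$ that meets $X_0$, let $s_Z$ be its defining section. Choose a Hermitian metric such that $|s_Z|$ is the corresponding $|z_i|$ near each vertex on $Z$, and is constant near the other vertices. Put $\lambda_Z=-\log|s_Z|$.

On $X_t$ we have $|\lambda_Z|\le CR$. Also $i\partial\bar\partial\lambda_Z$ is the restriction of a fixed smooth form that vanishes near the vertices. For a large fixed $A$, define on $X_t$
$$\beta=AR\,\omega_{\mathcal X}+\sum_Zi\partial\bar\partial(\lambda_Z^2)\ \ge\ R\,\omega_{\mathcal X}+\sum_Z2i\,\partial\lambda_Z\wedge\bar\partial\lambda_Z.$$
This is a Kähler form in the class $AR[\omega_{\mathcal X}]$. Since $\omega_{\mathcal X}\le CR^{-4}\omega_0$ on $U_p$,
$$\omega_0\le\beta\le C\omega_0\quad\text{on }U_p.\tag{13}$$

**Applying Theorem C.** Since $\omega$ is Ricci-flat, $\omega^n$ is a constant multiple of $|\Omega_t|^2$. The hypotheses and conclusions of Theorem A are unchanged when $\omega$ is scaled. For a given vertex $p$, scale $\omega$ so that (a) holds on $U_p$.

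Put $d_j=\int_{X_t}\omega^j\wedge\omega_{\mathcal X}^{n-j}$. The number $d_0$ is fixed. By (12), $d_n\le CR^n$, and then (i) gives $d_1\le CR$. The Khovanskii–Teissier inequalities $d_j^2\ge d_{j-1}d_{j+1}$ for Kähler classes [D, §5] give
$$d_{n-1}\le d_1^{n-1}d_0^{2-n}\le CR^{n-1}.$$
Hence
$$\int_{X_t}\beta\wedge\omega^{n-1}+\int_{X_t}\beta^{n-1}\wedge\omega=AR\,d_{n-1}+(AR)^{n-1}d_1\le CR^n,$$
which is (b). Finally, (c) follows from (ii), because $U_p$ deformation retracts onto $T_p$.

Theorem C gives a fibred open set $W_p\subset U_p$ whose fibres are isotopic to $T_p$. By (12), the complement of $W=\bigcup W_p$ has relative volume at most
$$C\big(R^{-\alpha}+R^{-1}\log R\big)\le CR^{-\alpha}.$$

**The phases agree.** The phase on $W_p$ is the argument of the nonzero period $\int_{T_p}\Omega_t$. So it suffices to show that the Poincaré duals $\gamma_p\in H^n(X_t,\mathbb R)$ of the tori $T_p$ are proportional. These classes are locally constant in $t$, so we may restrict to the punctured disc $t_1=\dots=t_m$.

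Over this disc, $H^n(X_t,\mathbb R)$ is a variation of Hodge structure, polarised by $[\omega_{\mathcal X}]$ through the Lefschetz decomposition. Passing to a finite cover if necessary, we may assume that the monodromy is unipotent. Let $\mathsf W_0\subset\dots\subset\mathsf W_{2n}$ be its weight filtration. We use two results of Schmid [S, §6]; see [CKS] for real polarisations.

- A flat class lies in $\mathsf W_l$ if and only if its squared Hodge norm is $O(|\log|t||^{l-n})$ along a ray.
- The weight filtration and the limit Hodge filtration form a mixed Hodge structure. In particular $\mathsf W_0$ has type $(0,0)$, so $\dim\mathsf W_0\le h^{0,n}(X_t)=1$.

Up to sign, $\gamma_p$ is represented by the form $R^{-n}\chi(x/R)\,dx_1\wedge\dots\wedge dx_n$ supported in $U_p$, where $\chi$ is a fixed bump function of integral $1$. By (13), its squared $L^2$ norm for $\beta$ is $O(R^{-n})$.

The $L^2$ norm of an $n$-form is scale invariant, and $[\beta]$ is a multiple of $[\omega_{\mathcal X}]$. So the Hodge norm of $\gamma_p$ is the least $L^2(\beta)$ norm of a representative. Hence every $\gamma_p$ lies in $\mathsf W_0$, and these classes are proportional. ∎

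### Proof of Theorem B

Let $\Omega_t$ be the Poincaré residue of $(\eta-tF)^{-1}$. The vertices are now the zero-dimensional strata. By transversality, each point of $\{\eta=0\}$ has coordinates $z_0,\dots,z_n$ in which the hypersurface is
$$z_0\cdots z_k=t\quad(k\le n)\qquad\text{or}\qquad z_0\cdots z_k=tz_{k+1}\quad(k\le n-1).$$
These coordinates depend smoothly on $F$ locally, so all constants are uniform on $\mathcal K$. In particular, the hypersurface is smooth for small $t\ne0$.

The first model was treated above, and it gives the charts $U_p$ when $k=n$. In the second model, the hypersurface is a graph over $\{|z_0\cdots z_k|\le C|t|\}$. This subset of a polydisc has Euclidean volume $O(|t|^2R^k)$, and $\Omega_t$ is $t^{-1}$ times a bounded multiple of the Euclidean holomorphic volume form. The mass is thus $O(R^k)=O(R^{n-1})$, and (12) holds.

Define $\lambda_Z$ as before, now for the components $Z$ of $\{\eta=0\}$. These functions are bounded below, but may be unbounded above on the hypersurface. In the definition of $\beta$, replace $\lambda_Z^2$ by $R^2\Psi(\lambda_Z/R)$. Here $\Psi$ is a fixed smooth convex function with $\Psi''=2$ on $[0,1]$ that is constant on $[2,\infty)$. The new function is smooth on $\mathcal N$, and
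$$i\partial\bar\partial\big(R^2\Psi(\lambda_Z/R)\big)\ge\Psi''(\lambda_Z/R)\,i\partial\lambda_Z\wedge\bar\partial\lambda_Z-CR\,\omega_{\mathcal N}.$$

On $U_p$ we have $0\le\lambda_Z\le R$ for the components through $p$. So $\beta$ is again Kähler, lies in the class $AR[\omega_{\mathcal N}]$, and satisfies (13). The rest of the proof is unchanged, with the phase argument applied to the pencil $t\mapsto\{\eta=tF\}$. ∎

## References

[A] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[BJ] S. Boucksom, M. Jonsson, *Tropical and non-Archimedean limits of degenerating families of volume forms*, J. Éc. polytech. Math. 4 (2017).

[BL] H. Blum, Y. Liu, *Valuative independence for Calabi–Yau varieties*, arXiv:2604.27890.

[CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

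[CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).

[D] J.-P. Demailly, *A numerical criterion for very ample line bundles*, J. Differential Geom. 37 (1993).

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[G] E. Goldstein, *Special Lagrangian submanifolds and algebraic complexity one torus actions*, arXiv:math/0003220.

[GW] M. Gross, P. M. H. Wilson, *Large complex structure limits of K3 surfaces*, J. Differential Geom. 55 (2000).

[HJMM] J. Hultgren, M. Jonsson, E. Mazzon, N. McCleerey, *Tropical and non-Archimedean Monge–Ampère equations for a class of Calabi–Yau hypersurfaces*, Adv. Math. 439 (2024).

[L1] Y. Li, *Strominger–Yau–Zaslow conjecture for Calabi–Yau hypersurfaces in the Fermat family*, Acta Math. 229 (2022).

[L2] Y. Li, *Metric SYZ conjecture and non-Archimedean geometry*, Duke Math. J. 172 (2023).

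[L3] Y. Li, *Valuative independence and metric SYZ conjecture*, arXiv:2605.00516.

[LT] Y. Li, V. Tosatti, *Diameter bounds for degenerating Calabi–Yau metrics*, J. Differential Geom. 127 (2024).

[LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).

[Lu] Y.-C. Lu, *Holomorphic mappings of complex manifolds*, J. Differential Geom. 2 (1968).

[Mc] R. McLean, *Deformations of calibrated submanifolds*, Comm. Anal. Geom. 6 (1998).

[R] W.-D. Ruan, *Generalized special Lagrangian torus fibration for Calabi–Yau hypersurfaces in toric varieties I–III*, arXiv:math/0303114, math/0303278, math/0309450.

[S] W. Schmid, *Variation of Hodge structure: the singularities of the period mapping*, Invent. Math. 22 (1973).

[SW] M. Sherman, B. Weinkove, *Interior derivative estimates for the Kähler–Ricci flow*, Pacific J. Math. 257 (2012).

[TY] G. Tian, S.-T. Yau, *Complete Kähler manifolds with zero Ricci curvature I*, J. Amer. Math. Soc. 3 (1990).

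[Z] Y. Zhang, *Collapsing of Calabi–Yau manifolds and special Lagrangian submanifolds*, Univ. Iagel. Acta Math. 54 (2017).
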